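\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{bthm}{Theorem}
\newtheorem{bcor}{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\m}{\mathfrak m}
\def\P{\mathbb P}
\def\O{\mathcal O}
\def\B{\mathcal B}
\def\D{\mathcal D}
\def\E{\mathcal E}
\def\F{\mathcal F}
\def\G{\mathcal G}
\def\T{\mathcal T}
\def\Y{\mathcal Y}
\newcommand{\End}{\operatorname{End}}
\newcommand{\cEnd}{\mathcal{E}nd}
\newcommand{\Spec}{\operatorname{Spec}}

\begin{document}

\title[Small Cohen--Macaulay modules on log canonical threefolds]{On the existence of small Cohen--Macaulay modules on log canonical threefolds}
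\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hochster's small Cohen--Macaulay conjecture has recently been shown to fail for isolated complex singularities of dimension $3$. We prove that it holds for all $3$-dimensional log canonical singularities in characteristic zero, isolated or not. In the main case, the module comes from a vector bundle on a root stack over a crepant model. The bundle is built from the Frobenius morphism in characteristic $p$, and it lifts to characteristic zero because the logarithmic tangent bundle is semistable along the exceptional divisor.
\end{abstract}

\maketitle

\section{Introduction}

Let $R$ be a Noetherian local ring. A \emph{small Cohen--Macaulay module} over $R$ is a non-zero finitely generated module of depth $\dim R$. Such a module can take the place of $R$ in many arguments that require the Cohen--Macaulay property, and Hochster \cite{h1,h2} conjectured that every complete local domain has one. In dimension at most $2$ the normalization will do. In dimension $3$ the conjecture was proved for graded domains over a perfect field of characteristic $p$ (Hartshorne, Hochster, Peskine--Szpiro, see \cite[\S 2]{a3}), for weakly $F$-split rings \cite{sc}, and under conditions on the deficiency modules \cite{st,x}.

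Over the complex numbers the conjecture is now known to be false. Let $S$ be a smooth projective surface and let $H$ be an ample and globally generated divisor such that
\begin{equation}
\label{obs}
H^2<K_S^2-8\chi(\O_S).
\end{equation}
Anghel \cite{a1,a2} found such pairs and deduced from Bogomolov's inequality that the cone over $(S,H)$ has no graded small Cohen--Macaulay module. The completed cone was treated, under additional hypotheses, by Chen \cite{ch} and OpenAI \cite{oai}, and under \eqref{obs} alone by Anghel and Chindea \cite{ac}. These counterexamples are isolated normal singularities of dimension $3$, and some of them have trivial canonical class.

It is then natural to ask whether the conjecture survives for the singularities of the minimal model program. Log terminal singularities are Cohen--Macaulay \cite[Thm.~5.22]{km}, so the question concerns log canonical ones. We answer it in dimension $3$. As usual, a variety $X$ is called log canonical if it is normal, $K_X$ is $\Q$-Cartier and all discrepancies are at least $-1$.

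\begin{bthm}
\label{main1}
Let $X$ be a complex log canonical threefold and let $x\in X$ be a closed point. Then $\widehat\O_{X,x}$ has a small Cohen--Macaulay module.
\end{bthm}

The ground field plays no role, so the result also applies to points of codimension $3$ on log canonical varieties of any dimension.

\begin{bcor}
\label{cor}
Let $R$ be a $3$-dimensional log canonical local ring, essentially of finite type over a field of characteristic zero. Then $\widehat R$ has a small Cohen--Macaulay module.
\end{bcor}

To see where the difficulty lies, assume that $x$ is an isolated singularity with $K_X\sim0$, and let $E$ be the exceptional divisor of a dlt modification $\pi:Y\to X$. In many cases, for example for the cone over an abelian surface, one can take the module $\pi_*L$ for a suitable torsion line bundle $L$. However, the dual complex of $E$ can be a closed orientable surface of any genus $g$ (see \cite{t} and \cite{k1}). Then $\omega_E$ is trivial and $\chi(\O_E)=2-2g$. For $g\ge2$ the right-hand side of \eqref{obs}, computed on $E$, is positive, and the local cohomology module $H^2_\m(\pi_*L)=H^1(E,L_{|E})$ has length at least $2g-2$ for every such $L$.

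This case, and its non-isolated analogue, are covered by the following result. Good models are introduced in Definition \ref{good}.

\begin{bthm}
\label{main2}
Let $\pi:(Y,E)\to X$ be a good model of $x\in X$ such that $E$ has a triple point. Assume that one of the following holds:
\begin{itemize}
\item[(a)] $E$ is compact and $H^1(E,\O_E)\neq0$.
\item[(b)] $E$ is not compact and there is a torsion line bundle $L$ on $Y$ with $R^1\pi_*L$ supported at $x$.
\end{itemize}
Then $\widehat\O_{X,x}$ has a small Cohen--Macaulay module.
\end{bthm}

Theorem \ref{main1} is a characteristic zero counterpart of Schoutens' theorem \cite{sc}, which is the closest earlier result. Like him, and like Hartshorne, Hochster and Peskine--Szpiro before him, we find Cohen--Macaulay modules in characteristic $p$ among the summands of a Frobenius direct image. By itself this says nothing over $\C$, since the reductions modulo $p$ of the cones satisfying \eqref{obs} also have small Cohen--Macaulay modules. Our task is to lift.

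To do so, we regard the Frobenius direct image as a sheaf on the $p$-th root stack of $(Y,E)$. The counterexamples in \cite{ch,oai} rest on semistability along the exceptional divisor; here semistability shows that all obstructions to lifting live on the reduced exceptional divisor. The latter has trivial dualizing sheaf, and the remaining obstructions are removed with the trace argument of Mukai and Artamkin \cite{mu,ar}. At the points where $(Y,E)$ is not simple normal crossing, the Frobenius direct image need not be locally free, and we first replace it by an iterated extension which is.

We do not treat log canonical pairs $(X,\Delta)$ with $K_X$ not $\Q$-Cartier, nor log canonical local rings of dimension at least $4$.

\section{Crepant models}

In this section $x\in X$ is a closed point of a complex log canonical threefold with $K_X\sim0$, and $\m$ is its maximal ideal. We freely replace $X$ by an affine \'etale neighbourhood of $x$. In particular, if $\pi:Y\to X$ is proper, we may extend a given finite \'etale cover of $\pi^{-1}(x)$ to $Y$. We use the terminology of \cite{km,k2}. For isolated singularities, the description of the exceptional divisor given below goes back to Ishii and Fujino, see \cite{f2}.

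\begin{defi}
\label{good}
A \emph{good model} of $x\in X$ is a projective birational morphism $\pi:Y\to X$, together with a reduced exceptional divisor $E=\sum E_i$, such that:
\begin{itemize}
\item[(i)] $Y$ is terminal, $(Y,E)$ is dlt, each $E_i$ is $\Q$-Cartier and $K_Y+E=\pi^*K_X\sim0$.
\item[(ii)] The set $\pi^{-1}(x)$ is a union $E^c$ of components of $E$.
\item[(iii)] Every stratum of $E$ meets $\pi^{-1}(x)$ in a non-empty connected set.
\end{itemize}
We set $E^h=E-E^c$ and $D_i=(E-E_i)_{|E_i}$. The strata of dimension $1$ and $0$ are called \emph{double curves} and \emph{triple points}.
\end{defi}

\begin{lemma}
\label{exist}
If $\O_{X,x}$ is not Cohen--Macaulay, then $x\in X$ has a good model.
\end{lemma}
\begin{proof}
A log canonical threefold has depth $3$ at every closed point that is not a log canonical center \cite[Thm.~7.20]{k2}. Hence $x$ is a log canonical center, and there is a $\Q$-factorial dlt modification $(Y_0,\Delta_0)$ of $X$ on which the sum $G_0$ of the components of $\Delta_0$ lying over $x$ is non-zero.

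Run the minimal model program over $X$ for $K_{Y_0}+\Delta_0-G_0\sim-G_0$. It ends with a $\Q$-factorial $Y_1$ on which the transform $-G_1$ of $-G_0$ is nef over $X$. By \cite[Lemmas 3.38 and 3.39]{km}, $G_1\neq0$ and its support is the whole fiber over $x$. Let $(Y_2,\Delta_2)$ be a $\Q$-factorial dlt modification of $(Y_1,\Delta_1)$. Its fiber over $x$ is the support of the pull-back of $G_1$, hence a union of components of $\Delta_2$.

The discrepancies of $(Y_2,\Delta_2)$ are integers, and $Y_2$ is smooth at the generic points of the log canonical centers. Therefore $Y_2$ is canonical, and no exceptional divisor of discrepancy $0$ over $Y_2$ has center contained in $\Delta_2$. Let $Y\to Y_2$ be a $\Q$-factorial terminalization. It is an isomorphism over the smooth locus, and the pull-back of each component of $\Delta_2$ is its strict transform. This gives (i) and (ii), and (iii) holds after passing to an \'etale neighbourhood of $x$.
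\end{proof}

From now on we fix a good model and we denote by $Q$ the set of points where $(Y,E)$ is not simple normal crossing.

\begin{lemma}
\label{loc}
The surfaces $E_i$ have Du Val singularities. After shrinking $X$, the set $Q$ is finite, contained in $E^c$ and disjoint from the double curves. At a point of $Q$, the index one cover of $E$ is \'etale locally a hypersurface $\{f=0\}\subset\mathbb A^4$, with coordinates $u,v,z,t$ and a linear action of $\mu_r$. The preimage of $E$ is $\{t=0\}$, both $t$ and $f$ are semi-invariant and, if $\chi$ is the character of $f$, one of the following holds:
\begin{itemize}
\item[(i)] $\chi$ is trivial.
\item[(ii)] $r=4$, $\chi$ has order $2$, $f=uv+h(z,t)$, and a generator of $\mu_4$ interchanges $u$ and $v$ up to scalars and rescales $z$.
\end{itemize}
\end{lemma}
\begin{proof}
By adjunction, $(E_i,D_i)$ is dlt and $K_{E_i}+D_i\sim0$. Hence $E_i$ has Du Val singularities outside $D_i$. Along $D_i$ the pair is simple normal crossing, since a singular point would contribute a non-integral coefficient to the different on $D_i$.

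Let $y\in E_i$, let $U$ be the index one cover of $E_i$ at $y$, with group $\mu_r$, and let $E'\subset U$ be the preimage of $E_i$. As $Y$ has isolated singularities, the cover is \'etale outside $y$. As $(Y,E_i)$ is plt, $E'$ is normal. If $E_i$ is smooth at $y$, it follows that $r=1$, so that $E_i$ is Cartier and $Y$ is smooth at $y$. This proves the assertions about $Q$.

If $y\in Q$, then $E'$ is a Cartier divisor $\{t=0\}$ with at worst a Du Val singularity, so $U$ is a hypersurface as stated. If $E'$ is smooth we take $f=z$, with $z$ invariant. Otherwise $E'\to E_i$ is one of the six types of cyclic covers between Du Val singularities listed in \cite[(4.10)]{r}. In five of them the equation of $E'$ is invariant. In the remaining one $r=4$, the weights are $(1,3,2)$ and the equation is $z_1^2+z_2^2+z^{2n-1}$. The equivariant Morse lemma in $z_1,z_2$ then gives (ii), with $u,v=z_1\pm\sqrt{-1}z_2$.
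\end{proof}

The next criterion will settle the easy cases.

\begin{lemma}
\label{crit}
Let $L$ be a torsion line bundle on $Y$ with $H^1(E^c,L_{|E^c})=0$. Then $\pi_*L$ has depth $3$ at $x$.
\end{lemma}
\begin{proof}
The module $\pi_*L$ is a direct summand of the normal ring of functions on the cyclic cover defined by $L$, so it has depth at least $2$. Grauert--Riemenschneider vanishing and duality give $H^i_{E^c}(Y,L)=0$ for $i\le2$. Hence the Leray spectral sequence gives
$$H^2_\m(\pi_*L)\cong H^0_\m(R^1\pi_*L).$$
Now $L(-E^c)\cong L(K_Y+E^h)$. We apply the torsion-freeness theorem of Koll\'ar, Ambro and Fujino \cite[Thm.~6.3(i)]{f1}, on a resolution that is an isomorphism outside $Q$. It says that the support of a non-zero section of $R^1\pi_*L(K_Y+E^h)$ contains the image of a stratum of $(Y,E^h)$. No such stratum lies in $E^c$, so this module has no $\m$-torsion. In the exact sequence
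$$H^0(E^c,L_{|E^c})\to R^1\pi_*L(-E^c)\to R^1\pi_*L\to0$$
the first map is therefore zero, and $H^0_\m(R^1\pi_*L)=0$.
\end{proof}

\begin{lemma}
\label{notriple}
If $E$ has no triple point, there is a torsion line bundle $L$ on $Y$ with $H^1(E^c,L_{|E^c})=0$.
\end{lemma}
\begin{proof}
It is enough to find $L$ on $E^c$. If $E$ is irreducible, then $K_E\sim0$, so either $H^1(\O_E)=0$ or $E$ is an abelian surface. In the latter case any non-trivial torsion line bundle works.

Assume that $E$ is reducible. A non-compact double curve would meet $E^c$ in a triple point, so the double curves are disjoint elliptic curves. Each compact $E_i$ has the non-zero anticanonical divisor $D_i$, hence is birationally ruled. Consider the sequence $0\to\omega_{E_i}\to\O_{E_i}\to\O_{D_i}\to0$. If $E_i$ is rational, it shows that $D_i$ is connected. If not, the components of $D_i$ dominate the base of the ruling, which is thus elliptic. Then $h^1(\O_{D_i})=2$ and $D_i$ consists of two sections. It follows that $E^c$ is a chain or a cycle, and that a rational component can occur only at an end of a chain.

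If there is a rational component, the Mayer--Vietoris sequence gives $H^1(\O_{E^c})=0$. If there is none, the sections identify the bases of consecutive rulings. When $E^c$ is a cycle we have $E=E^c$ and $H^2(\O_E)\ne0$. By Mayer--Vietoris again, the resulting automorphism of the base acts trivially on $H^1(\O)$, so it is a translation. Thus, for both chains and cycles, the pull-backs of a non-trivial torsion line bundle on the base glue to a torsion line bundle on $E^c$. It has no cohomology on any stratum, hence none on $E^c$.
\end{proof}

We now turn to the case in which there are triple points. Let $\Sigma$ be the dual complex of $E$.

\begin{lemma}
\label{triple}
Assume that $E$ has a triple point. Then every compact $E_i$ is rational and every compact double curve is a $\P^1$ with two triple points. If $E$ is compact, $\Sigma$ is a closed orientable surface and $H^i(E,\O_E)=H^i(\Sigma,\C)$. Moreover, if $H^1(\O_{E^c})\ne0$, then (a) or (b) of Theorem \ref{main2} holds for $Y$ or for an \'etale double cover of $Y$.
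\end{lemma}
\begin{proof}
All minimal strata have the same dimension \cite[Thm.~4.40]{k2}, so every stratum contains a triple point. By adjunction, a compact double curve is a $\P^1$ with two triple points. A non-compact one has exactly one, its intersection with $E^c$. A compact $E_i$ is birationally ruled and contains a cycle of rational curves, so it is rational, and then $D_i$ is connected. For non-compact $E_i$, the curve $D_i$ is connected by Definition \ref{good}(iii). Hence the link of each vertex is a circle or a segment, and $\Sigma$ is a compact connected surface, possibly with boundary.

Let $\Sigma^c,\Sigma^h\subseteq\Sigma$ be the dual complexes of $E^c,E^h$. The strata of $E^c$ have no higher cohomology of $\O$, so $H^i(\O_{E^c})=H^i(\Sigma^c,\C)$. If $E$ is compact, then $H^2(\O_E)\neq0$, so $\Sigma$ is closed and orientable, and $H^1(\O_E)\ne0$ is condition (a).

Assume that $E$ is not compact and that $H^1(\O_{E^c})\neq0$. The complex $\Sigma^h$ consists of $\partial\Sigma$ and finitely many interior vertices, and the open surface $\Sigma^\circ=\Sigma\setminus\Sigma^h$ retracts onto $\Sigma^c$. Thus finite covers of $\Sigma^\circ$ induce finite \'etale covers of $E^c$ and of $Y$. The ends of $\Sigma^\circ$ correspond to the connected components $T$ of $E^h$, and $T\cap E^c$ is a cycle of rational curves going once around the corresponding end.

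A loop around an end is non-zero in $H_1(\Sigma^\circ,\Q)$ unless $\Sigma^\circ$ is orientable with a single end. In that case $\Sigma^\circ$ has positive genus, and any connected double cover has two ends. Hence, after a double cover if necessary, there is a homomorphism $\psi:H_1(\Sigma^\circ,\Z)\to\Z$ that is non-zero on all these loops. Let $n$ be a large prime, and let $L$ be the line bundle of order $n$ defined by $\psi$ modulo $n$.

The associated cyclic cover $T'\to T$ is connected for each $T$. All strata of $T$ and $T'$ dominate a curve in $X$, so their Stein factorizations $\Gamma$ and $\Gamma'$ are smooth curves, each with one point over $x$. Suppose that $T'\to T$ splits over a general fiber $T_s$ of $T\to\Gamma$. Then $\Gamma'\to\Gamma$ is totally ramified of degree $n$. As $T'\to T$ is \'etale, $n$ divides all multiplicities in the special fiber of $T\to\Gamma$, which is impossible for large $n$.

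So $L$ is a non-trivial torsion line bundle on $T_s$, a connected nodal curve with trivial dualizing sheaf, and therefore $H^1(T_s,L_{|T_s})=0$. Since $R^1\pi_*L=R^1\pi_*(L_{|E})$ by Grauert--Riemenschneider vanishing, we get (b).
\end{proof}

\section{The Frobenius direct image on the root stack}
\label{frob}

In this section and in the next we work under the hypotheses of Theorem \ref{main2}. In case (a) we set $L=\O_Y$. Then $X\setminus\{x\}$ has rational singularities, so that $R^1\pi_*L$ is supported at $x$ in both cases.

Fix an ample divisor $H$ on $Y$. On each compact $E_i$ choose finitely many ample classes that span $N^1(E_i)$ and include $H_{|E_i}$. Campana and P\u aun \cite[Thm.~1.3]{cp} proved that, if $(S,D)$ is a projective simple normal crossing pair with $K_S+D$ pseudoeffective, then every torsion-free quotient of $\Omega^1_S(\log D)$ has pseudoeffective determinant. Applying this to the minimal resolution of $E_i$, we see that $\Omega^1_{E_i}(\log D_i)$ is semistable of degree $0$ for each chosen class. By the Mehta--Ramanathan theorem this is witnessed by its restriction to a curve, so it remains true after reduction modulo $p$.

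Spread out all the data over a smooth finitely generated $\Z$-algebra $\Lambda\subset\C$, localized so that the properties obtained so far hold in all fibers. Choose a closed point of $\Spec\Lambda$ of odd characteristic $p$, with $p\equiv1$ modulo the order of $L$ and modulo all the integers $r$ of Lemma \ref{loc}. Let $k=\overline{\mathbb F}_p$ and let $W$ be its ring of Witt vectors. Lifting \'etale coordinates at this point to algebraically independent elements of $W$, we obtain an \emph{injective} homomorphism $\Lambda\to W$.

Let $A$ be the completion of the local ring of $X_W$ at the reduction of $x$. It is a normal domain of dimension $4$, flat over $W$. Set $Y_n=Y_W\times_{X_W}\Spec A/p^n$. \emph{Until the end of Section \ref{lift}, we write $Y,E,L,Q$ for the objects in characteristic $p$}, so that $Y=Y_1$, and $\m$ is the maximal ideal of $A/p$. We denote the absolute Frobenius by $F$.

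The fibers of $\pi$ have dimension at most $2$, so $H^2(Y,-)$ is right exact. It is not affected by changing a sheaf at finitely many points, and we apply it to sheaves on $Y\setminus Q$ by choosing any coherent extension.

\begin{defi}
A vector bundle on $Y\setminus Q$, or on $E^c\setminus Q$, is \emph{balanced} if its restriction to each compact $E_i$ is strongly semistable of degree $0$ for each of the chosen ample classes.
\end{defi}

Duals, extensions, direct summands and locally free quotients of degree $0$ of balanced bundles are balanced. So are tensor products, by the theorem of Ramanan and Ramanathan \cite[Thm.~6.1]{la}.

\begin{lemma}
\label{tan}
The bundle $T_Y(-\log E)$ is balanced, and it is trivial on each compact double curve.
\end{lemma}
\begin{proof}
On $E_i$ it is an extension of $T_{E_i}(-\log D_i)$ by $\O$. Suppose that some Frobenius pull-back of this semistable rank $2$ sheaf is unstable, and let $M$ be the maximal destabilizing subsheaf of the first such pull-back. By Cartier descent, $M$ is not preserved by the canonical connection. We get a non-zero map $M^{\otimes2}\to\Omega^1_{E_i}\subseteq\Omega^1_{E_i}(\log D_i)$, which contradicts semistability since $\deg M>0$. On a compact double curve, the bundle is an extension of $T_{\P^1}(-\log(0+\infty))=\O$ by $\O^{\oplus2}$.
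\end{proof}

\begin{lemma}
\label{van}
Let $\T$ be a balanced bundle on $Y\setminus Q$. Then $H^2(Y,\T(-E))=0$ in case (a), and $H^2(Y,\T)=0$ in case (b).
\end{lemma}
\begin{proof}
Set $G=E$ in case (a) and $G=0$ in case (b). By the theorem on formal functions, it is enough to show that $H^2(\T(-G)\otimes\O_Z)=0$ for every divisor $Z>0$ supported on $E^c$. We claim that some component $E_i$ of $Z$ satisfies
\begin{equation}
\label{neg}
(Z+G-E)\cdot E_i\cdot H<0.
\end{equation}
Write $Z+G-E=Z_+-Z_-$, with $Z_\pm$ effective and without common components. If $Z_+\neq0$, then $(Z_+-Z_-)\cdot Z_+\cdot H\le Z_+^2\cdot H<0$, because $Z_+$ cuts a contracted curve on a general member of $|mH|$, $m\gg0$. If $Z_+=0$, we are in case (b), $Z$ is reduced and $Z_-=E-Z\ne0$. As $E$ is connected, some component of $Z$ meets $Z_-$ along a curve. This proves \eqref{neg}.

The kernel of $\T(-G)\otimes\O_Z\to\T(-G)\otimes\O_{Z-E_i}$ agrees with $\T(E_i-Z-G)_{|E_i}$ outside $Q$. By Serre duality on $E_i$, its $H^2$ is dual to the space of maps $\T\to\O(Z+G-E)$ on $E_i\setminus Q$. This space is zero by \eqref{neg}, and we conclude by induction on $Z$.
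\end{proof}

Let $Y^\natural\to Y$ be the Deligne--Mumford stack given by the charts of Lemma \ref{loc}, on which every $E_i$ is Cartier. Let $\Y$ be the stack obtained from $Y^\natural$ by taking a $p$-th root $\E_i$ of each $E_i$, and set $\E=\sum\E_i$. The same construction gives flat liftings $\Y_n$ and $\E_n$ over $W/p^n$. These stacks are tame \cite{aov}, so the direct image by $c:\Y_n\to Y_n$ is exact. We omit $c^*$ from the notation.

Since $F^*E_i=pE_i$, the Frobenius of $Y^\natural$ factors through a finite morphism
$$\Phi:Y^\natural\to\Y\qquad\hbox{with}\qquad\Phi^*\E_i=E_i.$$
Set $V=\Phi_*\O$. It is a Cohen--Macaulay sheaf of rank $p^3$, locally free outside $Q$. In the language of parabolic sheaves \cite{bv}, it is $F_*\O_Y$ with the filtration by the subsheaves $F_*\O_Y(-\sum a_iE_i)$.

\begin{lemma}
\label{diff}
We have $V=\O_\Y\oplus B$ for some sheaf $B$. The bundle $\D=(\Phi^*V)^\vee$ on $Y\setminus Q$ is balanced and trivial on the compact double curves. For a line bundle $N$ on $Y$ and $j\in\Z$ we have, outside $Q$,
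\begin{equation}
\label{end}
c_*\big(\cEnd(V)\otimes N(-j\E)\big)=F_*\big(\D\otimes N^{p}(-jE)\big).
\end{equation}
\end{lemma}
\begin{proof}
Let $\sigma$ be a generator of $\omega_Y(E)$. The section $\sigma^{1-p}$ of $\omega_Y^{1-p}$ has divisor $(p-1)E$. It defines a map $\varphi:F_*\O_Y\to\O_Y$ that sends $F_*\O_Y(-\sum a_iE_i)$ into $\O_Y(-\sum\lceil a_i/p\rceil E_i)$, that is, a map $V\to\O_\Y$. At a triple point, $\sigma$ is a unit times $dt_1\wedge dt_2\wedge dt_3/t_1t_2t_3$, so $\varphi(1)$ does not vanish there. Hence $\varphi(1)$ is a unit of the local ring $H^0(\O_Y)$, and $\O_\Y\to V$ splits.

Formula \eqref{end} follows by adjunction. It identifies $\D$ with the algebra of $\O_Y^p$-linear endomorphisms of $\O_Y$ preserving all the ideals $\O_Y(-\sum a_iE_i)$, viewed as a left $\O_Y$-module. Take local coordinates $t_1,t_2,t_3$ with $E=\{t_1\cdots t_s=0\}$. Set $\theta_i=t_i\partial/\partial t_i$ for $i\le s$ and $\theta_i=\partial/\partial t_i$ for $i>s$. Then $\D$ is free on the monomials $\theta_1^{a_1}\theta_2^{a_2}\theta_3^{a_3}$ with $0\le a_i<p$. The graded pieces of the filtration by order are thus the truncated symmetric powers of $T_Y(-\log E)$. They are quotients of its tensor powers and have trivial determinant, so Lemma \ref{tan} applies.
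\end{proof}

In the compact case we also need to control the endomorphisms of $V_{|\E}$.

\begin{lemma}
\label{twist}
Assume (a). Then:
\begin{itemize}
\item[(i)] The algebra $H^0(\E\setminus Q,\cEnd(V))$ is commutative and reduced.
\item[(ii)] There is a line bundle $P$ on $Y$, of prime order $\ell>p$, such that for all $j\not\equiv0\pmod\ell$
$$H^0(\E\setminus Q,\cEnd(V)\otimes P^j)=0\qquad\hbox{and}\qquad H^2(\Y,\cEnd(V)\otimes P^j)=0.$$
\end{itemize}
\end{lemma}
\begin{proof}
Let $\T$ be the restriction of $\D$ or $\D^\vee$ to $E\setminus Q$. A section of $\T$ vanishing at a triple point vanishes on the double curves through it, since $\T$ is trivial on them. A section vanishing on a double curve vanishes on the components containing it, by semistability. Hence the sections of $\T$ inject into the fiber at one triple point. The same holds on the cover of $E$ induced by any connected finite cover of $\Sigma$.

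At a triple point each $t_i\D$ is a two-sided ideal, and the fiber of $\D$ is the algebra
$$k[\theta_1,\theta_2,\theta_3]/(\theta_1^p-\theta_1,\theta_2^p-\theta_2,\theta_3^p-\theta_3)\cong k^{p^3}.$$
By \eqref{end}, this proves (i).

Each character of $H_1(\Sigma,\Z)$ of finite order prime to $p$ defines a torsion line bundle $N$ on $E$, and thus on $Y$. Given finitely many distinct characters, the direct sum of the spaces $H^0(\T\otimes N)$ consists of sections of $\T$ on a connected abelian cover, so it has dimension at most $p^3$. Therefore $H^0(\T\otimes N)=0$ for all but finitely many characters.

By Lemma \ref{van} and Serre duality on $E$, whose dualizing sheaf is trivial, the dual of $H^2(Y,\D\otimes N)$ embeds in $H^0(E\setminus Q,\D^\vee\otimes N^{-1})$. As $\Sigma$ has positive genus, it has characters of every order. By \eqref{end}, any one of sufficiently large prime order gives (ii).
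\end{proof}

In case (b) we set $P=\O_Y$. By Lemmas \ref{van}, \ref{diff} and \ref{twist}, in both cases we have
\begin{equation}
\label{h2}
H^2(\Y,\cEnd(B)\otimes P^j)=0\qquad\hbox{for }0<|j|<p.
\end{equation}

\section{A vector bundle that lifts to characteristic zero}
\label{lift}

We first remove the singularities of $B$ at the points of $Q$.

\begin{lemma}
\label{free}
Let $y\in Q$. On the completion of $\Y$ at $y$ there is a locally free sheaf with a filtration having $p$ graded pieces, all isomorphic to $B$.
\end{lemma}
\begin{proof}
We use the notation of Lemma \ref{loc} and set $S=k[[u,v,z,t]]$. The modules $F_*(t^aS)$, $a\in\Z$, define a locally free sheaf on the $p$-th root stack of $[\Spec S/\mu_r]$ along $\{t=0\}$. Its restriction to $\{f=0\}$ is locally free, and it is given by the modules $F_*(t^aS/t^af^pS)$. The powers of $f$ filter it with graded pieces $V\otimes\chi^j$, $0\le j<p$.

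Call two sheaves stably isomorphic if they become isomorphic after adding locally free summands. The stack is Gorenstein, so the group $\operatorname{Ext}^1$ of two Cohen--Macaulay sheaves depends only on their stable classes, and corresponding extensions are stably isomorphic. Hence it is enough to prove that $V\otimes\chi$ is stably isomorphic to $V$, since we can then replace the graded pieces by $B$, one at a time.

There is nothing to prove in case (i) of Lemma \ref{loc}. In case (ii), grade $S/(f)$ by $\Z/p$, with $\deg u=1$, $\deg v=-1$ and $\deg z=\deg t=0$. Forgetting the $\mu_4$-action, this gives a decomposition $V=\bigoplus_{a\in\Z/p}V_a$, and a generator of $\mu_4$ interchanges $V_a$ and $V_{-a}$. The summand $V_0$ comes from $k[[u^p,v^p,z,t]]/(u^pv^p+h^p)$, so it is locally free. The operator equal to $1$ on $V_a$ and to $-1$ on $V_{-a}$, for $1\le a\le\frac{p-1}2$, anticommutes with the generator. It is thus an isomorphism $V/V_0\cong(V/V_0)\otimes\chi$.
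\end{proof}

\begin{prop}
\label{bundle}
There is a vector bundle $\B$ on $\Y$ with a filtration whose graded pieces are $B\otimes P^j$, $0\le j<p$. If $\F=c_*\B\otimes L$, then $H^1(Y,\F)=0$ and $H^0(Y,\F)$ is a small Cohen--Macaulay $A/p$-module.
\end{prop}
\begin{proof}
Starting from $\B_0=B$, we construct extensions
$$0\to B\otimes P^j\to\B_j\to\B_{j-1}\to0$$
that agree, at each point of $Q$, with the successive quotients of the filtered sheaf of Lemma \ref{free}. The local extension classes form a section of $\mathcal{E}xt^1(\B_{j-1},B\otimes P^j)$, a sheaf supported on $Q$. The obstruction to realizing it by a global extension lies in $H^2(\mathcal{H}om(\B_{j-1},B\otimes P^j))$, which is zero by \eqref{h2}. Then $\B=\B_{p-1}$ is locally free.

Let $N$ be any of the line bundles $P^j\otimes L$, $j\in\Z$. They are permuted by $N\mapsto N^p$. We check that $H^1(Y,N)$ has finite length. In case (b) this is the hypothesis. In case (a), the geometric fibers of $\pi$ over the punctured spectrum have dimension at most $1$ and $H^1(\O)=0$. So they are simply connected, $N$ is trivial \'etale locally on the punctured spectrum, and $R^1\pi_*N$ vanishes there because $R^1\pi_*\O_Y$ does.

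Moreover, $H^0(Y,N)$ is a summand of a normal ring of dimension $3$, finite over $A/p$. Hence $H^i_\m(H^0(Y,N))$ has finite length for $i\le2$.

Let $\lambda(-)$ denote the length of $H^1(Y,-)$, or the length of $H^i_\m(H^0(Y,-))$ for some $i\le2$. As $k$ is perfect, $\lambda$ is unchanged by $F_*$. The splitting $F_*(N^p)=N\oplus(c_*B\otimes N)$ gives
$$\lambda(c_*B\otimes N)=\lambda(N^p)-\lambda(N).$$
The right-hand sides add up to zero as $N$ varies, so they are all zero. Thus each graded piece of $\F$ has no $H^1$, and its module of sections has depth $3$. The same follows for $\F$.
\end{proof}

\begin{prop}
\label{lifting}
The bundle $\B$ extends to a compatible system of vector bundles on the stacks $\Y_n$, $n\ge1$.
\end{prop}
\begin{proof}
In case (b) the obstructions lie in $H^2(\Y,\cEnd(\B))$, which is zero by Lemmas \ref{van} and \ref{diff}. Assume (a). We will first lift $\B_{|\E}$, in three steps.

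\begin{claim}
\label{simple}
$\B_{|\E}$ is a direct sum of vector bundles $\G$ such that $\End(\G)=k$ and $\det\G$ is torsion.
\end{claim}
\begin{proof}
By Lemma \ref{twist}(ii), on $\E\setminus Q$ there are no non-zero maps between distinct graded pieces of $\B$. Hence an endomorphism of $\B_{|\E}$ preserves the filtration on $\E\setminus Q$ and is determined by its action on the graded pieces. By Lemma \ref{twist}(i), the finite-dimensional algebra $\End(\B_{|\E})$ is commutative and reduced. So it is a product of copies of $k$, and its idempotents give the decomposition.

Each $\Phi^*\G$ is a summand of the restriction of $\Phi^*\B$ to $E$, so it is balanced by Lemma \ref{diff}. The chosen ample classes still span $N^1(E_i)$ in characteristic $p$, as $E_i$ is rational. Therefore $\det\G$ is numerically trivial. A power of it descends to $E$, and a numerically trivial line bundle on a projective scheme over $\overline{\mathbb F}_p$ is torsion.
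\end{proof}

\begin{claim}
\label{det}
Let $N_n$ be a line bundle on $\E_n$ whose restriction $N$ to $\E$ is torsion. Then $N_n$ lifts to $\E_{n+1}$.
\end{claim}
\begin{proof}
Each stratum of $\E$ has $H^0(\O)=k$ and $H^1(\O)=H^2(\O)=0$, by Lemma \ref{triple} and tameness. Hence the restrictions of any line bundle on $\E$ to the components lift formally to $W$, uniquely up to isomorphism, and the gluing isomorphisms along the double curves lift as well. The failure of the cocycle condition at the triple points is a $2$-cochain on $\Sigma$ with values in $1+pW$. Its class does not depend on the choices, and we obtain a homomorphism
$$\operatorname{Pic}(\E)\to H^2(\Sigma,1+pW)\cong1+pW.$$
Here we used that $\Sigma$ is a closed orientable surface. As $p$ is odd, the target is torsion-free, so $N$ is in the kernel.

Now choose the liftings and the gluing isomorphisms so that they extend those of $N_n$. The cochain then takes values in $1+p^nW$. Since $H^2(\Sigma,1+p^nW)\to H^2(\Sigma,1+pW)$ is injective, it is the coboundary of a cochain with values in $1+p^nW$. Correcting the gluing isomorphisms by the latter gives the required lifting.
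\end{proof}

\begin{claim}
\label{summand}
Each $\G$ in Claim \ref{simple} extends to a compatible system of vector bundles on the stacks $\E_n$.
\end{claim}
\begin{proof}
The dualizing sheaf of $\Y$ is $\omega_Y(E)\otimes\O_\Y(-\E)\cong\O_\Y(-\E)$, so that of $\E$ is trivial. Locally over $E$, the stack $\E$ is the quotient of a finite $E$-scheme by a finite diagonalizable group scheme. Hence Serre duality on $\E$ follows from duality on $E$ and duality for finite morphisms, by taking invariants. It identifies the trace
$$H^2(\E,\cEnd(\G))\to H^2(\E,\O_\E)$$
with the dual of $k\to\End(\G)$. So the trace is an isomorphism, even if $p$ divides the rank of $\G$.

Let $\G_n$ be a lifting of $\G$ to $\E_n$. The trace of the obstruction to lifting $\G_n$ is the obstruction to lifting $\det\G_n$, as in \cite{mu,ar}. This vanishes by Claim \ref{det}.
\end{proof}

We can now finish the proof of Proposition \ref{lifting}. By Claim \ref{summand} there are compatible liftings $\overline\B^{(n)}$ of $\B_{|\E}$ to $\E_n$. Suppose that $\B^{(n)}$ is a lifting of $\B$ to $\Y_n$ that restricts to $\overline\B^{(n)}$. Gluing it to $\overline\B^{(n+1)}$ along $\E_n$, we get a vector bundle on the closed substack $\Y_n\cup\E_{n+1}$ of $\Y_{n+1}$. The ideal of this substack has square zero and is isomorphic to $\O_\Y(-\E)$. So the obstruction to extending the bundle to $\Y_{n+1}$ lies in $H^2(\Y,\cEnd(\B)(-\E))$, which is zero by Lemmas \ref{van} and \ref{diff}.
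\end{proof}

\section{Proof of Theorem \ref{main2}, Theorem \ref{main1} and Corollary \ref{cor}}

We return to the complex numbers, beginning with Theorem \ref{main2}.

\begin{proof}[Proof of Theorem \ref{main2}]
Let $\B^{(n)}$ be the bundles given by Proposition \ref{lifting}, and let $\F_n=c_*\B^{(n)}\otimes L_W$ on $Y_n$. Since $c_*$ is exact, there are exact sequences
$$0\to\F_1\xrightarrow{\,p^n\,}\F_{n+1}\to\F_n\to0.$$
By Proposition \ref{bundle}, $H^1(\F_n)=0$ for all $n$. Therefore
$$M=\varprojlim H^0(Y_n,\F_n)$$
is a $p$-adically complete $A$-module without $p$-torsion, and $M/pM=H^0(\F_1)$. The latter is a small Cohen--Macaulay module over $A/p$. Hence $M$ is finitely generated of depth $4$. As $A$ is a domain, $M$ has full support.

Let $K$ be the fraction field of $W$ and let $\mathfrak p\subset A$ be the ideal of the section $x_W$. The completion of $A_{\mathfrak p}$ is $\widehat\O_{X_K,x_K}$, and the completion of $M_{\mathfrak p}$ is a small Cohen--Macaulay module over it. Since $\Lambda\to K$ is injective and $K$ has the cardinality of the continuum, the inclusion $\Lambda\subset\C$ extends to an embedding $K\subset\C$. Then $X_K\otimes_K\C=X$, and $\widehat\O_{X_K,x_K}\to\widehat\O_{X,x}$ is a flat local homomorphism whose closed fiber is a field. Base change along it preserves depth and gives the required module.
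\end{proof}

Next, we collect the various cases.

\begin{proof}[Proof of Theorem \ref{main1}]
Let $X'\to X$ be a finite surjective morphism from a normal threefold and let $x'$ be a point over $x$. A small Cohen--Macaulay module over $\widehat\O_{X',x'}$ is also one over $\widehat\O_{X,x}$. The index one cover of $X$ is log canonical \cite[Cor.~5.21]{km}, so we may assume that $K_X\sim0$. We may also assume that $\O_{X,x}$ is not Cohen--Macaulay.

By Lemma \ref{exist} there is a good model $(Y,E)$, and $H^1(\O_{E^c})\neq0$ by Lemma \ref{crit}. If $E$ has no triple point, Lemmas \ref{notriple} and \ref{crit} give a small Cohen--Macaulay module of rank one. If $E$ has a triple point, then by Lemma \ref{triple} one of the conditions (a), (b) holds for $Y$ or for an \'etale double cover $Y'$. In the latter case $Y'$ is a good model of $\Spec H^0(\O_{Y'})$, which is finite over $X$. We conclude by Theorem \ref{main2}.
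\end{proof}

Finally, we change the ground field.

\begin{proof}[Proof of Corollary \ref{cor}]
We can write $R=\O_{X,x}$, where $X$ is a threefold over a field $K$ of characteristic zero and $x$ is a closed point. After a finite extension of $K$ we may assume that $x$ is rational. Then $X$, $x$ and a system of parameters $t=(t_1,t_2,t_3)$ are defined over a finitely generated subfield $K_0$, which we embed in $\C$. Being log canonical is not affected by these changes of field.

The henselized local ring $R_0$ of the model over $K_0$ is finite over the henselization $A_0$ of $K_0[t]$ at the origin. For a field $K'\supseteq K_0$, a small Cohen--Macaulay module over $R_0\otimes_{A_0}K'[[t]]$ is the same as a non-zero module that is finite and free over $K'[[t]]$. In rank $n$, it is therefore given by an $A_0$-algebra homomorphism $R_0\to\operatorname{Mat}_n(K'[[t]])$, that is, by a solution in $K'[[t]]$ of a finite system of polynomial equations over $A_0$.

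By Theorem \ref{main1}, for some $n\ge1$ the system has a solution in $\C[[t]]$. By Artin approximation \cite{art} it has a solution in algebraic power series, and hence in $D[[t]]$ for a finitely generated $K_0$-algebra $D\subset\C$. Choose a $K_0$-homomorphism from $D$ to a finite extension $K'$ of $K$. We obtain a small Cohen--Macaulay module over $\widehat R\otimes_KK'$, and thus over $\widehat R$.
\end{proof}

\end{document}
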